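\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fD}{\mathfrak D}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\bG}{\breve G}
\newcommand{\bB}{\breve B}
\newcommand{\bT}{\breve T}
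\newcommand{\GG}{\mathbf G}
\newcommand{\TT}{\mathbf T}
\newcommand{\tW}{\widetilde W}
\newcommand{\sa}{\mathsf a}
\newcommand{\sfb}{\mathsf b}
\newcommand{\sh}{\mathsf h}
\newcommand{\sK}{\mathsf K}
\newcommand{\sM}{\mathsf M}
\newcommand{\sR}{\mathsf R}
\newcommand{\St}{\mathrm{St}}
\newcommand{\der}{\mathrm{der}}
\newcommand{\fl}{\mathrm{fl}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Corr}{Corr}
\DeclareMathOperator{\Cyc}{Cyc}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\DL}{DL}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title{The Breuil--M\'ezard conjecture for tame types}
\author{Claude}
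\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the geometric Breuil--M\'ezard conjecture for potentially crystalline
deformation rings of all regular Hodge types and all tame inertial types, over
every finite extension of $\Q_p$. The representations may take values in any split
reductive group with connected center that satisfies the standard hypotheses at
$p$. This includes $\GL_n$ for every $p$ and $\mathrm E_8$ for $p>5$. There is no
genericity condition, and no bound on the weights or on the ramification.

The proof is local. It expresses the special fibers as traces of Frobenius
correspondences on a smooth stack of log prismatic crystals.

It follows that a mod $p$ representation with one regular crystalline lift has
crystalline lifts of every sufficiently regular Hodge type compatible with its
abelianization.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
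\tableofcontents

\section{Introduction}

Fix a $p$-adic field $F$ with residue field $k$ and ramification index $e$, and a
split connected reductive group $\bG\supset\bB\supset\bT$ over $\Z_p$. We assume
throughout that the center of $\bG$ is a torus, and that $\bG$ satisfies the
\emph{standard hypotheses}: its derived group is simply connected, $p$ is good,
and $\Lie\bG_{\F_p}$ has a nondegenerate invariant bilinear form. Examples are
$\GL_n$ for all $p$, $\mathrm{GSp}_{2n}$ for $p>2$, $\mathrm G_2$ and
$\mathrm F_4$ for $p>3$, and $\mathrm E_8$ for $p>5$. Let $G/\cO_F$ be the split
dual group, and put
\[
D:=[F:\Q_p]\dim\bG/\bB .
\]

Let $\cO$ be the ring of integers of a sufficiently large $p$-adic field, with
uniformizer $\varpi$ and residue field $\F$. Choose $\eta\in X_*(\bT)$ pairing to
$1$ with every simple root. A regular Hodge type is a tuple $\lambda+\eta$, where
$\lambda=(\lambda_\kappa)_{\kappa:F\to\bar\Q_p}$ is dominant. The cyclotomic
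character has weight $+1$. Let $V(\lambda)$ be the algebraic representation of
$G(\cO_F)$ of highest weight $\lambda$. To a tame inertial type $\tau$,
Deligne--Lusztig theory attaches a representation $\sigma(\tau)$ of $G(k)$
(Definition~\ref{def:type}).

For $\bar\rho:\Gal_F\to\bG(\F)$, let $R=R_{\bar\rho}$ be the framed deformation
ring. It has a unique $\cO$-flat quotient $R^{\lambda+\eta,\tau}$ whose points in
finite $\cO[1/p]$-algebras are the potentially crystalline lifts of type
$(\lambda+\eta,\tau)$. The generic fiber of this quotient is regular of pure
dimension $\dim\bG+D$, or empty \cite{Kis08,BG19}. Write $\Cyc(\bar\rho)$ for the
group of cycles of dimension $\dim\bG+D$ on $\Spec R/\varpi$, and $K_0(G(k))$ for
the Grothendieck group of $\bar\F_p$-representations of $G(k)$.

\begin{thm}[Theorem~\ref{thm:BM}]\label{thm:main}
For every $\bar\rho$ there is a unique homomorphism
$\cZ:K_0(G(k))\to\Cyc(\bar\rho)$ such that
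\[
[R^{\lambda+\eta,\tau}/\varpi]=\cZ\bigl(\overline{V(\lambda)\otimes\sigma(\tau)}\bigr)
\]
for all dominant $\lambda$ and all tame inertial types $\tau$.
\end{thm}

This is the geometric Breuil--M\'ezard conjecture \cite{EG14} for tame types.
Taking Hilbert--Samuel multiplicities gives its numerical form \cite{BM02}. A
linear relation between cycles on the Emerton--Gee stack can be tested on versal
rings, so the version on the stack \cite[\S8]{EG23} follows as well.

As an application we determine the large Hodge types in which crystalline lifts
exist.

\begin{thm}[Theorem~\ref{thm:lifts}]\label{thm:intro-lifts}
Suppose that $\bar\rho$ has a potentially crystalline lift of regular Hodge type
and tame inertial type. Then there are a character $\psi$ of $Z_G(k)$ and an
integer $N$ with the following property. If
$\langle\alpha,\lambda_\kappa\rangle\ge N$ for all simple roots $\alpha$ and all
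$\kappa$, then $\bar\rho$ has a crystalline lift of Hodge type $\lambda+\eta$ if
and only if $\overline{V(\lambda)}$ has central character $\psi$.
\end{thm}

The hypothesis holds for every $\bar\rho$ when $\bG=\GL_n$ \cite{EG23}. For $p$
larger than the Coxeter number, Lin \cite{Lin26} obtains it for every $\bar\rho$
when $\bG=\mathrm F_4$ or $[F:\Q_p]>\frac12\dim\bG$.

The proof of Theorem~\ref{thm:main} needs the following estimate. It says that
the reduced Emerton--Gee stack has dimension at most $D$.

\begin{thm}[Theorem~\ref{thm:count}]
As $q$ runs through the powers of $p$, the number of continuous homomorphisms
$\Gal_F\to\bG(\F_q)$ is $O(q^{\dim\bG+D})$.
\end{thm}

\subsection{Past works}

\subsubsection{The qualitative conjecture}
Emerton and Gee \cite{EG23} label the components of the reduced stack for $\GL_n$
by Serre weights, and place each of them in a crystalline special fiber. Lin
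treats classical groups in \cite{Lin25}, and the cases just quoted in
\cite{Lin26}, which is our starting point. These results concern the support of
the special fibers. The Breuil--M\'ezard conjecture concerns their
multiplicities.

\subsubsection{The quantitative conjecture}
For $\GL_2(\Q_p)$ the conjecture is known through the $p$-adic Langlands
correspondence, starting with \cite{Kis09,Pas15}. Gee and Kisin \cite{GK14} prove
the potentially Barsotti--Tate case for $\GL_2$. For dimension three and minimal
weight, see \cite{BLL26}.

In general rank there have been two directions. Le, Le Hung, Levin and Morra
\cite{LLHLM23}, and then Feng and Le Hung \cite{FLH23}, treat unramified $F$ and
generic tame types, with weights small relative to $p$. Bartlett \cite{Bar23}
allows ramified $F$ and proves an inequality in the crystalline case. Pham and
Yin \cite{PY26} improve it to an equality when, roughly, the weight gaps over
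each embedding of $k$ sum to at most $p+e-1$. Both directions use a local model
in an affine flag variety, and the restrictions come from that model.

\subsection{The strategy}

\subsubsection{Crystals without Frobenius}
A crystalline lattice is a prismatic crystal together with a Frobenius structure
\cite{BS23}. We first forget the Frobenius structure. The remaining stack $\cB$,
of log crystals with Iwahori level, is smooth for every $F$. Frobenius structures
are the fixed points of a Hecke correspondence on $\cB$. Intersecting with the
diagonal turns a cycle on this correspondence into a cycle on $\Spec R/\varpi$,
which we call its trace.

\subsubsection{Relations}
Over a single crystal the Hecke correspondence can be too large once the weights
exceed $p$. Over the whole of $\cB$ it always has the expected dimension, and its
top cycles are determined by equivariant localization. The affine Weyl group acts
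on these cycles from both sides, and the trace identifies the two actions up to
Frobenius. This symmetry implies all the relations that we need.

\subsubsection{Sources of the ideas}
The use of localization, of the two affine Weyl group actions and of Jantzen's
formula comes from \cite{FLH23}. Degenerations of products of flag varieties come
from \cite{Bar23} and are localized in \cite{PY26}. Our dimension count on
Schubert cells is modeled on \cite{LLHLM23}. The cyclicity of the trace is the
partial Frobenius argument from the theory of shtukas.

\subsection{Final thoughts}
We do not treat wild types or nonzero monodromy. We also do not prove that
$\cZ(\sigma)$ is effective for each Serre weight $\sigma$.
Theorem~\ref{thm:intro-lifts} does not construct the first lift. The proof of
Theorem~\ref{thm:main} uses neither the existence of lifts nor any machine
computation.

There are three parts:
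\begin{itemize}
\item \textbf{Part I} constructs the trace in characteristic $p$;
\item \textbf{Part II} computes it in terms of Deligne--Lusztig characters;
\item \textbf{Part III} shows that potentially crystalline special fibers are
traces.
\end{itemize}

\bigskip
\phantomsection
\addcontentsline{toc}{part}{Part I: Frobenius traces mod $p$}
\noindent{\large Part I: Frobenius traces mod $p$}

\section{Counting mod $p$ Galois representations}

In this section groups are over $\bar\F_p$, and $\fg=\Lie\bG$. By the standard
hypotheses $\fg\cong\fg^*$, there are finitely many nilpotent orbits, and
centralizers are smooth \cite[\S\S2.8--2.9]{Jan04}. In particular the orbit of
$y\in\fg$ has tangent space $[\fg,y]$.

A rational cocharacter $\nu$ grades $\fg$. We write $\fg_{\ge r}$, $\fg_{(0,1)}$
and so on for sums of weight spaces. Let $P_\nu$ be the parabolic with Lie
algebra $\fg_{\ge0}$. For $r>0$ let $U_{\nu,r}$ be its normal subgroup generated
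by the root groups of weight $\ge r$. Fix a Weyl-invariant rational inner product
on cocharacters.

Let $S$ be a finite $p$-subgroup of $\bG$, or a nilpotent element of $\fg$. Call
$\nu$ \emph{adapted} to $S$ if $S\subset U_{\nu,1}$, respectively
$S\in\fg_{\ge1}$. Call it \emph{optimal} if it is adapted and of minimal norm.
The next lemma is a form of Kempf's theorem \cite{Kem78}.

\begin{lem}\label{lem:kempf}
The optimal cocharacters for $S$ form a single $P_\nu$-conjugacy class. As $S$
varies, they lie in finitely many $\bG$-conjugacy classes.
\end{lem}

\begin{proof}
Adapted cocharacters exist. Those in a given maximal torus, if there are any,
form a polyhedron $\{\nu:\langle\alpha,\nu\rangle\ge1\text{ for }\alpha\in\Sigma\}$
for some set of roots $\Sigma$. It has a unique point of minimal norm, and there
are finitely many $\Sigma$. Any two cocharacters can be moved into one maximal
torus by conjugating each inside its own parabolic.
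\end{proof}

Fix $\nu$. Write $P=P_\nu$, $U_r=U_{\nu,r}$, $\bar P=P/U_1$ and
$V=\fg_{\ge1}/\fg_{\ge2}$. Note that $\bar P$ acts on $V$.

\begin{lem}\label{lem:H2}
Let $\rho:\Gal_F\to P(\bar\F_p)$ be such that $\nu$ is optimal for the image $S$
of wild inertia. Then $H^2(\Gal_F,\fg_{\ge1})\cong H^2(\Gal_F,V)$.
\end{lem}

\begin{proof}
By Tate duality it suffices to show that each $S$-invariant
$y\in\fg/\fg_{>-1}$ lies in $\fg_{>-2}/\fg_{>-1}$. Suppose that its lowest
component $y_0\ne0$ has weight $-c\le-2$. Let $g\in S$ have leading term
$v\in\fg_1$. The component of $gy-y$ of weight $1-c$ is $[v,y_0]$, so
$[v,y_0]=0$.

Let $\nu'$ be optimal for $y_0$. By Lemma~\ref{lem:kempf}, $P_{\nu'}$ contains the
stabilizer of the line through $y_0$. So every such $v$ lies in $\Lie P_{\nu'}$,
and we may assume that $\nu$ and $\nu'$ lie in one maximal torus. Since $-\nu/c$
is adapted to $y_0$, convexity gives $(\nu',-\nu/c)\ge(\nu',\nu')>0$. For small
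rational $\varepsilon>0$, the cocharacter $\nu+\varepsilon\nu'$ is then adapted to
$S$ and shorter than $\nu$. This is a contradiction.
\end{proof}

\begin{lem}\label{lem:tame}
The sum of $\#H^2(\Gal_F,V(\F_q))$ over all tame $\rho_0:\Gal_F\to\bar P(\F_q)$ is
$O(q^{\dim\bar P+\dim\fg_{(0,1)}})$.
\end{lem}

\begin{proof}
By duality the sum counts triples $(s,f,y)$. Here $s$ and $f$ are the images of a
generator of tame inertia and of Frobenius, and $y\in V^*$ is scaled by $s$ and
$f$ through prescribed constants. The element $s$ is semisimple and conjugate to
$s^{\#k}$, so it lies in one of finitely many conjugacy classes. Fix $s\in\bT$,
with centralizer $C\subset\bar P$. It suffices to show that the pairs $(f,y)$ form
a variety of dimension at most $\dim C+\dim\fg_{(0,1)}$.

We use the tangent space argument of Richardson and Vinberg. Identify $V^*$ with
$\fg_{(-2,-1]}$, which consists of nilpotent elements. Let $\mathrm{pr}$ be the
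$\bT$-equivariant projection of $\fg$ onto the prescribed $s$-eigenspace of $V^*$.
Cut this eigenspace into finitely many smooth pieces $Y$, each inside one
nilpotent orbit, on which $\dim C_y$ is constant. For $y\in Y$ we have
\[
T_yY\subset\mathrm{pr}[\fg,y]=\mathrm{pr}[\fg^s_{(-1,1)},y].
\]
The subspace $\mathrm{pr}[\fg^s_{[0,1)},y]$ is tangent to the orbit $Cy$. Hence
$\dim Y\le\dim C-\dim C_y+\dim\fg_{(-1,0)}$. For fixed $y$, the possible $f$ form
at most one coset of $C_y$.
\end{proof}

\begin{thm}\label{thm:count}
We have $\#\Hom(\Gal_F,\bG(\F_q))=O(q^{\dim\bG+D})$.
\end{thm}

\begin{proof}
Put $d=[F:\Q_p]$. By Lemma~\ref{lem:kempf}, the optimal parabolic for the image of
wild inertia is defined over $\F_q$ and contains the image of $\Gal_F$. At the
cost of a factor $O(q^{\dim\bG/P})$ we may therefore fix $\nu$ in $\bT$, and count
those $\rho:\Gal_F\to P(\F_q)$ for which $\nu$ is optimal.

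Fix the tame quotient $\rho_0$ of $\rho$. The group $\Gal_F$ has a finite number
$n$ of topological generators, so all lifts of $\rho_0$ to $P(\F_q)$ factor
through one finite quotient. The relations of this quotient define a closed
subscheme of $U_1^n$ whose $\F_q$-points are the lifts. Give each root coordinate
its $\nu$-weight as degree. Multiplication, inversion and conjugation by $P$
respect the degree filtration. So the equations have degree bounded independently
of $q$ and $\rho_0$.

The tangent space at $\rho$ lies in $Z^1(\Gal_F,\fg_{\ge1})$. If $\nu$ is optimal,
the latter has dimension $r=(d+1)\dim U_1+\dim H^2(\Gal_F,V)$, by the Euler
characteristic formula and Lemma~\ref{lem:H2}. These $\rho$ lie on components of
dimension at most $r$, so by B\'ezout there are $O(q^r)$ of them. Now sum over
$\rho_0$ using Lemma~\ref{lem:tame}. The final exponent is
\[
\dim\bG+\dim\fg_{(0,1)}+d\dim\fg_{\ge1}\le\dim\bG+D.\qedhere
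\]
\end{proof}

\section{Crystals with parahoric level}

\begin{notation}
Put $\GG=\prod_{j:k\to\F}\bG$, so that $\GG(A)=\bG(W(k)\otimes_{\Z_p}A)$ for
$\cO$-algebras $A$. Let $\mathbf B\supset\TT$ be its Borel and torus, and let $W$
be its Weyl group. Then $D=e\dim\GG/\mathbf B$. Put $X=X_*(\TT)$,
$X_{(p)}=X\otimes\Z_{(p)}$ and $\tW=X\rtimes W$. Elements of $\tW$ are written
$t^\nu v$, and $\sgn(t^\nu v)=\det v$.

The Frobenius of $W(k)$ permutes the factors of $\GG$ by an automorphism
$\varsigma$. Put $\phi=p\varsigma$ on $X$, and
$\phi(t^\nu v)=t^{\phi\nu}\varsigma(v)$. We number the $e$ embeddings of $F$ above
each $j$. A weight is then a tuple $\lambda=(\lambda_1,\dots,\lambda_e)\in X^e$. We
view $\eta$ diagonally in $X$.
\end{notation}

\subsection{The period rings}
Let $\pi\in F$ be a uniformizer with Eisenstein polynomial $E$. Let
$\fS=W(k)[\![u]\!]$, with $\varphi(u)=u^p$. Consider the prismatic envelopes
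\[
\fD^{(n)}:=\fS[z_1,\dots,z_n]\{z_1/E,\dots,z_n/E\}^\wedge,
\qquad\varphi(1+z_i)=(1+z_i)^p .
\]
Put $u_0=u$ and $u_i=u(1+z_i)$. Substituting the $u_i$ for one another makes
$\fD^{(\bullet)}$ a cosimplicial $\delta$-ring, and preserves the ideals $(u)$ and
$(E)$. This is the \v Cech nerve of the log Breuil--Kisin prism, studied by Du and
Liu \cite{DL21}. Write $\fD=\fD^{(1)}$, $z=z_1$, $x=z/E$ and $J=\ker(\fD\to\fS)$.
Then
\begin{equation}\label{eq:u1}
u_1-u=uEx .
\end{equation}

\begin{lem}\label{lem:ring}
\begin{enumerate}
\item Each $\fD^{(n)}$ is flat over $\fS$.
\item The cochain complex of $\fD^{(\bullet)}/(p,u)$ is exact in degrees $\ge2$,
and its space of $1$-cocycles is $kx$.
\item We have $\varphi(J)\subset EJ$. Moreover $\varphi(x)/E\equiv cx$ modulo
$(p,u)$, for some $c\in k^\times$.
\end{enumerate}
\end{lem}

\begin{proof}
These envelopes are flat and commute with base change
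\cite[Proposition~3.13]{BS22}. This gives (1). It also shows that $\fD^{(n)}/u$ is
the completion of the $\delta$-subring of $W(k)[1/p][z_1,\dots,z_n]$ generated by
the $y_i=z_i/p$. Since $\varphi(y_i)\in py_i\Z[y_i]$, this subring contains all
divided powers of the $y_i$ \cite[Lemma~2.35]{BS22}. For the same reason the
divided power polynomial algebra is $\delta$-stable, so the two are equal.

Thus $\fD^{(\bullet)}/(p,u)$ is the cobar complex of the divided power Hopf algebra
on one primitive generator $x$. Its first differential is zero, and its
cohomology is $\mathrm{Ext}^\bullet_{k[\theta]}(k,k)$. This gives (2).

For $n\ge1$ we have $\varphi^n(x)\varphi^n(E)=\varphi^n(z)\in E\fD$. The ring
$\fD/E$ is $p$-torsion free, and $\varphi^n(E)$ is $p$ times a unit there. So all
$\varphi^n(x)$ with $n\ge1$ vanish in $\fD/E$. Hence so do all
$\varphi(\delta^nx)$ with $n\ge0$. The $\delta^nx$ generate $J$ topologically and
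$\fD=\fS\oplus J$, so $\varphi(J)\subset EJ$. Finally, modulo $u$,
\[
\frac{\varphi(x)}E=\frac{(1+E(0)x)^p-1}{E(0)\varphi(E(0))}
\equiv\frac p{\varphi(E(0))}\,x\pmod p .
\]
For $p=2$ this uses $x^2\in2(\fD/u)$.
\end{proof}

\subsection{Pairs and Galois representations}
Let $A$ be an $\cO$-algebra in which $p$ is nilpotent. Let $\fS_A$ and
$\fD_A^{(n)}$ be the $u$-adic completions of $\fS\otimes_{\Z_p}A$ and
$\fD^{(n)}\otimes_{\Z_p}A$. Extend $\varphi$ to them $A$-linearly. Put
$L\GG(A)=\bG(\fS_A[1/u])$.

A \emph{cocycle} is an element $\epsilon\in\bG(\fD_A[1/u])$ with
$\epsilon_{02}=\epsilon_{01}\epsilon_{12}$. It is automatically $1$ modulo $J$. The
loop group acts on cocycles by
\[
g\cdot\epsilon:=g(u)\,\epsilon\,g(u_1)^{-1}.
\]
A \emph{pair} $(\epsilon,g)$ consists of a cocycle and an element $g\in L\GG(A)$
with $\varphi(\epsilon)=g\cdot\epsilon$. An element $h\in L\GG(A)$ gives an
isomorphism from $(\epsilon,g)$ to $(h\cdot\epsilon,\varphi(h)gh^{-1})$.

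\begin{prop}\label{prop:galois}
If $A$ is a finite ring, the groupoid of pairs is equivalent to the groupoid of
continuous homomorphisms $\Gal_F\to\bG(A)$, functorially in $A$.
\end{prop}

\begin{proof}
By \cite[\S3]{BS23}, \'etale $\varphi$-modules over $\fD_A^{(n)}[1/u]$ are
equivalent to $A$-local systems on the generic fiber of the perfectoid ring
$S_n=\fD^{(n)}_{\mathrm{perf}}/E$. Here $S_0$ is the ring of integers of the
completion $F_\infty$ of $F(\pi^{1/p^\infty})$. By the universal property, an
$S_0$-map from $S_n$ to a perfectoid ring is an $n$-tuple of compatible systems of
$p$-power roots of unity. So these generic fibers form the \v Cech nerve of the
pro-\'etale cover $\Spa F_\infty\to\Spa F$.

Descent and the Tannakian formalism now give the assertion for $\bG$-torsors.
Torsors over $A$ are trivial by Lang's theorem. Torsors over $\fS_A[1/u]$ are
trivial because $\bG$ is smooth, and is an extension of a split torus by a simply
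connected group, so that its $H^1$ over a nonarchimedean local field vanishes.
\end{proof}

Explicitly, each $\gamma\in\Gal_F$ gives a map $\fD\to A_{\inf}$ with
$u\mapsto[\pi^\flat]$ and $u_1\mapsto\gamma[\pi^\flat]$. Write $\epsilon(\gamma)$
for the image of $\epsilon$. Choose $y\in\bG(W(\mathbb C_p^\flat)\otimes A)$ with
$\varphi(y)=gy$. The representation is
\begin{equation}\label{eq:rho}
\rho(\gamma)=y^{-1}\epsilon(\gamma)\gamma(y).
\end{equation}

\subsection{Level structures}
Let $\xi\in X_{(p)}$, and choose $m$ prime to $p$ with $m\xi\in X$. Put
$\fS_m=\fS[u^{1/m}]$ and $\fD_m^{(\bullet)}=\fS_m\otimes_\fS\fD^{(\bullet)}$, with
$u_i^{1/m}=u^{1/m}(1+z_i)^{1/m}$. These are the period rings of $F(\pi^{1/m})$.

Let $P_\xi\subset L\GG$ be the group of those $g$ for which $u^{-\xi}gu^\xi$ is
integral. Define $P_{\xi,r}$ and $P_{\xi,r+}$ by asking that $u^{-\xi}gu^\xi$ be
$1$ modulo $u^r$ and $u^{r+1/m}$ respectively. We use the same notation for points
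in $\fD_A^{(n)}$. As the derived group is simply connected, $P_\xi$ is a connected
parahoric, whose Weyl group is the stabilizer $W_\xi\subset\tW$. The $P_{\xi,r}$
are its Moy--Prasad subgroups. The \emph{base alcove} is the alcove on which
$P_\xi$ is the Iwahori $I$ lifting $\mathbf B$. For $\xi$ in it, put
$I^+=P_{\xi,0+}$ and $I_e^+=P_{\xi,e+}$.

\begin{defn}
Let $Z_\xi$ be the functor of cocycles $\epsilon$ such that $u^{-\xi}\cdot\epsilon$
is integral and is $1$ modulo $u^{1/m}$. Let $Z'_\xi\subset Z_\xi$ be the
subfunctor where it is $1$ modulo $u^{1/m}E$. Put
\[
\cB_\xi:=[Z_\xi/P_\xi],\qquad\cB'_\xi:=[Z'_\xi/P_\xi].
\]
\end{defn}

The group $P_\xi$ preserves both functors by \eqref{eq:u1}. For $w=t^\nu v$ put
$\dot w=u^\nu\dot v$. By Lemma~\ref{lem:ring}(3), and because
$u^{-w\xi}\dot wu^\xi$ is constant,
\begin{equation}\label{eq:levels}
\varphi(Z_\xi)\subset Z'_{\phi\xi},\qquad\dot w\cdot Z_\xi=Z_{w\xi}.
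\end{equation}

\emph{Until the end of Section~\ref{sec:loc} we work over $\F$.} Write $Z(Q)$ for
the cocycles with values in a group $Q$. Since $z=u^ex$, the cocycle
$u^\xi\cdot1=(1+z)^{-\xi}$ lies in $P_{\xi,e}$, and it lies in $P_{\xi,e+}$ if
$\xi\in pX_{(p)}$. Hence
\[
Z_\xi=Z(P_{\xi,0+}),\qquad
Z'_\zeta=Z(P_{\zeta,e+})\quad\text{for }\zeta\in pX_{(p)} .
\]
In particular $\cB_\xi$ depends only on the facet of $\xi$. For the base alcove we
write $\cB_I$.

\begin{lem}\label{lem:smooth}
Let $Q$ be a finite intersection of groups $P_{\xi,r+}$ with $r\ge0$. Let $Q'$ be a
deep Moy--Prasad subgroup that is normal in $Q$. Then $Z(Q/Q')$ is a
$\TT$-equivariant tower of torsors under vector groups, and so are the transition
maps as $Q'$ shrinks. Its tangent space at $1$ has the same $\TT$-weights as
$\Lie(Q/Q')$.
\end{lem}

\begin{proof}
The group $Q$ is a product of affine root groups. So $Q/Q'$ has a central
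filtration whose graded pieces are sums of affine root spaces $\mathfrak q$. On
$\fD_A^{(\bullet)}$, such a piece is a sum of base changes of the complex in
Lemma~\ref{lem:ring}(2), because $u_i/u\equiv1$ modulo $u$. The obstruction to
lifting a cocycle through this piece lies in $H^2=0$. The lifts form a torsor
under $\mathfrak q\,x$.
\end{proof}

The next lemma is a form of Cartier descent.

\begin{lem}\label{lem:cartier}
Consider the map
\[
\Psi:I^+\times Z(I^+)\to Z(I_e^+),\qquad(h,\epsilon)\mapsto h^{-1}\cdot\varphi(\epsilon).
\]
From a sufficiently deep truncation of the source to a given truncation of the
target, $\Psi$ is smooth and surjective with irreducible fibers.
\end{lem}

\begin{proof}
Give $u^n\fg_\alpha$ the depth $(n,\operatorname{ht}\alpha)$ and $u^n\Lie\TT$ the
depth $(n,0)$. Order depths lexicographically. This defines a filtration $I^r$ of
$I^+$ with $[I^r,I^s]\subset I^{r+s}$. For $r=(n,l)$ write $r+e=(n+e,l)$ and
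$r/p=(n/p,l)$.

Multiply $h$ on the right by an element of $I^r$ with leading term $Y$. Then
$\Psi$ changes by an element of $I^{r+e}$ with leading term $nu^eYx$. Indeed
$u_1^n-u^n\equiv nu^{n+e}x$ modulo $u^{n+e+1}$, and commutators with $I_e^+$ have
larger depth. Next, change $\epsilon$ by an element of $I^{r/p}$ with leading term
$Y'x$. By Lemma~\ref{lem:ring}(3), $\Psi$ changes by an element of $I^{r+e}$ with
leading term $cu^e\varphi(Y')x$.

Thus $\Psi$ induces maps $(I^+/I^r)\times Z(I^+/I^{r/p})\to Z(I_e^+/I^{r+e})$. On
passing to the next depth, the new fibers are torsors mapping to one another along
the linear map $(Y,Y')\mapsto nY+c\varphi(Y')$. This map is surjective: use $Y$ if
$p\nmid n$, and $Y'$ if $p\mid n$. The lemma follows by induction.
\end{proof}

\section{Correspondences and traces}\label{sec:corr}

An \emph{object} is a stack $\cB_\xi$, or a stack $\cB'_\zeta$ with
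$\zeta\in pX_{(p)}$. An object $\cB=[Z(Q)/P]$ has truncations
$\cB^{[n]}=[Z(Q/P_n)/(P/P_n)]$, where $P_n$ is the Moy--Prasad subgroup of depth
$n$. They are smooth quotient stacks of finite type by Lemma~\ref{lem:smooth}. We
use their Chow groups $A_*$ with rational coefficients \cite{EdG98,Kre99}. The
diagonal of a smooth stack gives a refined Gysin map $\diag^!$.

\subsection{Convolution}
Let $\cB=[Z/P]$ and $\cC=[Z^*/P^*]$ be objects, and let $i\in\{0,1\}$. For a
projective subscheme $\Omega\subset L\GG/P^*$ stable under $\varphi^i(P)$, put
\[
\cH_\Omega:=\bigl[\{(\epsilon,gP^*)\in Z\times\Omega:
g^{-1}\cdot\varphi^i(\epsilon)\in Z^*\}/P\bigr].
\]
It maps to $\cB$ by $\epsilon$, and to $\cC$ by $g^{-1}\cdot\varphi^i(\epsilon)$.
There is a constant $n_\Omega$ such that
$g^{-1}\varphi^i(P_n)g\subset P^*_{p^in-n_\Omega}$ on $\Omega$. So for large $n$
the stack $\cH_\Omega$ is pulled back from a stack $\cH_\Omega^{[n]}$ that is
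projective over $\cB^{[n]}$ and maps to $\cC^{[p^in-n_\Omega]}$. Define
\[
\Corr^i_r(\cB,\cC):=\varinjlim_{\Omega,n}A_{\dim\cB^{[n]}+r}(\cH_\Omega^{[n]}).
\]
The limit is under pushforward in $\Omega$ and smooth pullback in $n$. We call $i$
the degree.

Let $c\in\Corr^i_r(\cB,\cC)$ and $c'\in\Corr^{i'}_{r'}(\cC,\cC')$, with
$i+i'\le1$. Pull back $c\times c'$ along the diagonal of a truncation of $\cC$.
Then push forward along the proper map
$(\epsilon,g,g')\mapsto(\epsilon,\varphi^{i'}(g)g')$. This defines an associative
product $c*c'\in\Corr^{i+i'}_{r+r'}(\cB,\cC')$.

\subsection{Fixed points}
Now let $\cC=\cB$ and $i=1$. For large $n$, the second projection of
$\cH_\Omega^{[n]}$ lifts to $\cB^{[n+1]}$. Since
$\cH_\Omega^{[n+1]}=\cB^{[n+1]}\times_{\cB^{[n]}}\cH_\Omega^{[n]}$, the pullback of
$\cH_\Omega^{[n]}$ along the diagonal of $\cB^{[n]}$ is independent of $n$. It is
therefore the stack of pairs
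\[
\cY=\cY_\Omega:=\bigl[\{(\epsilon,g):\epsilon\in Z,\ gP\in\Omega,\
\varphi(\epsilon)=g\cdot\epsilon\}/P\bigr].
\]
In particular $\cY$ is a quotient stack of finite type.

\begin{lem}\label{lem:YR}
Fix $\bar\rho$. The points of $\cY$ whose pair is identified with the universal
deformation of $\bar\rho$ form a projective $R/\varpi$-scheme $\cY_R$.
\begin{enumerate}
\item The map $\cY_R\to\cY$ is flat, and pullback along it raises dimensions by
$\dim\bG$.
\item The image of $\cY_R$ in $\Spec R/\varpi$ has dimension at most $\dim\bG+D$.
\end{enumerate}
\end{lem}

\begin{proof}
The construction is Kisin's \cite{Kis08}. Over an Artinian quotient of $R/\varpi$,
let $(\epsilon_R,g_R)$ be the universal pair. Consider those $hP\in L\GG/P$ for
which $(h^{-1}\cdot\epsilon_R,\,g)$ lies in $\cY$, where
$g=\varphi(h)^{-1}g_Rh$. This is a closed condition. The equation
$\varphi(h)=g_Rhg^{-1}$ bounds the poles of $h^{\pm1}$ in a faithful
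representation, because $\varphi$ multiplies pole orders by $p$. We obtain
compatible projective schemes with compatible ample bundles. They algebraize to
$\cY_R$ by formal GAGA. The map to $\cY$ algebraizes by Tannaka duality
\cite{HR19}.

By Proposition~\ref{prop:galois}, a deformation of a closed point of $\cY_R$ is a
deformation of its image in $\cY$ together with a lift of the framing. So the map
is formally smooth of relative dimension $\dim\bG$ at closed points. This gives
(1).

For (2), let $\cV$ be an irreducible component of $\cY$. Let $\mathcal K$ classify
two points of $\cV$ together with an isomorphism of their pairs. By the same bound
on poles, the projections $\mathcal K\to\cV$ are projective. Their fiber dimension
along the diagonal is upper semicontinuous. Let $r$ be its minimum, attained on a
dense open $\cV^\circ$. Each pair over $\F_q$ underlies $O(q^r)$ points of
$\cV^\circ$, uniformly. By Theorem~\ref{thm:count}, the groupoid $\cV^\circ(\F_q)$
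has cardinality $O(q^{D+r})$. So $\dim\cV\le D+r$ by Lang--Weil.

Now $\cV_R$ has dimension at most $\dim\bG+D+r$. Moreover
$\cV_R\times_R\cV_R=\cV_R\times_\cV\mathcal K$, so the fibers of $\cV_R\to\Spec R$
have dimension at least $r$ at every point. This gives (2).
\end{proof}

By (2), the group $A_{\dim\bG+D}$ of the image of $\cY_R$ is a group of cycles,
with no rational equivalences. Flat pullback followed by proper pushforward thus
gives a map
\begin{equation}\label{eq:push}
A_D(\cY)\to A_{\dim\bG+D}(\cY_R)\to\Cyc(\bar\rho)_\Q .
\end{equation}

\begin{defn}
For $c\in\Corr^1_D(\cB,\cB)$, let $\Tr(c)\in\Cyc(\bar\rho)_\Q$ be the image of
$\diag^!c\in A_D(\cY_\Omega)$ under \eqref{eq:push}.
\end{defn}

\begin{prop}\label{prop:cyclic}
The trace is well defined. If $c\in\Corr^0_r(\cB,\cC)$ and
$c'\in\Corr^1_{D-r}(\cC,\cB)$, then $\Tr(c*c')=\Tr(c'*c)$.
\end{prop}

\begin{proof}
Since $\varphi$ multiplies precision by $p$, we can choose large $n$ and $n'$ such
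that $c$ lives over $\cB^{[n]}\times\cC^{[n']}$ and $c'$ lives over
$\cC^{[n']}\times\cB^{[n]}$. Pull back $c\times c'$ along both diagonals. The
result is a class on the stack of chains
\[
\epsilon_2=g^{-1}\cdot\epsilon_1,\qquad\epsilon_1=g'^{-1}\cdot\varphi(\epsilon_2).
\]
This stack maps properly to the two fixed point stacks, by
$(\epsilon_1,\varphi(g)g')$ and by $(\epsilon_2,g'g)$. Gysin maps commute with each
other and with proper pushforward. So the two images of our class are
$\diag^!(c*c')$ and $\diag^!(c'*c)$. The two pairs are isomorphic through $g^{-1}$,
so these classes have the same image under \eqref{eq:push}.

Taking for $c$ the graph of $\cB^{[n+1]}\to\cB^{[n]}$ shows that the trace is
independent of $n$. It is independent of $\Omega$ by compatibility with proper
pushforward.
\end{proof}

\bigskip
\phantomsection
\addcontentsline{toc}{part}{Part II: The combinatorics of the trace}
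\noindent{\large Part II: The combinatorics of the trace}

\section{Localization}\label{sec:loc}

Let $\sK$ be the fraction field of $\operatorname{Sym}X^*(\TT)_\Q$. Let
$\sK\rtimes\tW$ be the twisted group algebra, in which translations commute with
$\sK$. Extend $\phi$ to it by $\varsigma$ on $\sK$. Put
\[
\mathbf 1_\xi:=\frac1{\#W_\xi}\sum_{v\in W_\xi}v,\qquad
\mathbf s_\xi:=\sum_{v\in W_\xi}\sgn(v)\,v .
\]

Let $c\in\Corr^i_r(\cB,\cC)$, where $\cC$ has parahoric $P_\xi$. Restrict the group
to $\TT$, take the Gysin pullback to the cocycle $1$, and push forward to $\Omega$.
After reparametrizing $\TT$ by $\varsigma^i$, we get a class in $A_*^\TT(\Omega)$
for the usual action. By the localization theorem \cite{EdG98b} it is uniquely a
sum $\sum k_w[\dot wP_\xi]$ over $\tW/W_\xi$, with $k_w\in\sK$. Define
\[
\loc(c):=\sum k_w\,w\,\mathbf 1_\xi\in\sK\rtimes\tW .
\]
Any other $\TT$-fixed cocycle gives the same class. Indeed, by
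Lemma~\ref{lem:smooth} and homotopy invariance, pullback from $\Omega$ to
$Z(Q/P_n)\times\Omega$ is an isomorphism on equivariant Chow groups.

\begin{lem}\label{lem:mult}
If $c'$ has degree $i'$, then $\loc(c*c')=\phi^{i'}(\loc c)\,\loc(c')$.
\end{lem}

\begin{proof}
Convolution with $c'$ is linear over the equivariant Chow ring of a point. It
commutes with Gysin pullback and with proper pushforward. So we may restrict $c$
to the fiber over $1$, apply the localization theorem on that fiber, and replace
$c$ by one fixed point $\dot w$. Its image in $\cC$ is the $\TT$-fixed cocycle
$\dot w^{-1}\cdot1$. The restriction of $c'$ to this cocycle has class $\loc(c')$,
and convolution translates that class by $\varphi^{i'}(\dot w)$. This holds for
every representative of $wW_\xi$, so it holds for their average.
\end{proof}

By \eqref{eq:levels}, the points $g=1$ and $g=\dot w$ define correspondences
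\[
\Phi_\xi\in\Corr^1_0(\cB_\xi,\cB'_{\phi\xi}),\qquad
[w]\in\Corr^0_0(\cB_{w\xi},\cB_\xi).
\]
Their localizations are $\mathbf 1_{\phi\xi}$ and $w\mathbf 1_\xi$.

Let $\xi$ lie in the closure of the base alcove. Put $N_\xi=\dim P_\xi/I$, and let
$\beta_\xi$ be the product of the weights of $\Lie P_\xi/\Lie I$. We have
$Z_\xi\subset Z(I^+)$. So the fundamental classes of $Z_\xi\times P_\xi/I$ and of
$Z_\xi\times\{1\}$ define
\[
\sa_\xi\in\Corr^0_{N_\xi}(\cB_\xi,\cB_I),\qquad
\sfb_\xi\in\Corr^0_{-N_\xi}(\cB_I,\cB_\xi).
\]

\begin{lem}\label{lem:ab}
We have $\loc(\sa_\xi)=\beta_\xi^{-1}\mathbf s_\xi$ and
$\loc(\sfb_\xi)=(-1)^{N_\xi}\beta_\xi\mathbf 1_\xi$. Moreover
\[
\loc(\sfb_\xi*\sa_\xi)=(-1)^{N_\xi}\mathbf s_\xi,\qquad
\sa_\xi*\sfb_\xi=(-1)^{N_\xi}\,\#W_\xi\cdot[1].
\]
\end{lem}

\begin{proof}
The tangent weights of $P_\xi/I$ at $v$ have product $\sgn(v)\beta_\xi$. The normal
weights of $Z_\xi$ in $Z(I^+)$ are those of $I^+/P_{\xi,0+}$, and their product is
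$(-1)^{N_\xi}\beta_\xi$. This gives the first two formulas, and
Lemma~\ref{lem:mult} gives the third. The product $\sa_\xi*\sfb_\xi$ is supported
on the identity correspondence, which is irreducible of relative dimension $0$. So
it is a multiple of $[1]$, and Lemma~\ref{lem:mult} determines the multiple.
\end{proof}

The following proposition is the reason why no bound on the weights is needed.

\begin{prop}\label{prop:inj}
The map $\loc$ is injective on $\Corr^1_D(\cB_I,\cB_I)$.
\end{prop}

\begin{proof}
We may take $\Omega$ to be a union of Schubert varieties. Let $\cH_w$ be the part
of $\cH^{[n]}_\Omega$ over the cell $I^+\dot wI/I$. For $g=h\dot w$ with
$h\in I^+$, the defining condition reads
\[
\Psi(h,\epsilon)\in Z(Q_w),\qquad Q_w:=I_e^+\cap\dot wI^+\dot w^{-1}.
\]
By Lemmas~\ref{lem:smooth} and~\ref{lem:cartier}, $\cH_w$ is smooth and
irreducible, and this condition has codimension $\dim I_e^+/Q_w$.

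So the dimension of $\cH_w$ relative to $\cB_I^{[n]}$ is the number of affine roots
that occur in $I^+$ but in neither $I_e^+$ nor $\dot wI^+\dot w^{-1}$. For each
root $\alpha$, exactly $e$ affine roots of gradient $\alpha$ occur in $I^+/I_e^+$.
At most one of $\pm\alpha$ is the gradient of an affine root occurring in $I^+$ but
not in $\dot wI^+\dot w^{-1}$. Hence the relative dimension is at most
$e\dim\GG/\mathbf B=D$. It follows that $\Corr^1_D(\cB_I,\cB_I)$ has a basis
consisting of the closures of certain $\cH_w$.

Over the cell, the equivariant class of $\cH_w$ is pulled back by $\Psi$ from the
class of $Z(Q_w)$. It is therefore the product of the weights of $I_e^+/Q_w$. These
weights are roots, because $Q_w$ contains the torus part of $I_e^+$. So the product
is nonzero, and
\[
\loc[\overline{\cH_w}]\in\sK^\times w+\sum_{w'<w}\sK w'.
\]
Such elements are linearly independent.
\end{proof}

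Put $\sM:=\loc\Corr^1_D(\cB_I,\cB_I)$. By Proposition~\ref{prop:inj} we may view
$\Tr$ as a linear map on $\sM$.

\begin{cor}\label{cor:bimodule}
For $c\in\sM$ and $w\in\tW$, both $cw$ and $\phi(w)c$ lie in $\sM$, and
\begin{equation}\label{eq:cyclic}
\Tr(cw)=\Tr(\phi(w)c).
\end{equation}
\end{cor}

\begin{proof}
By Lemma~\ref{lem:mult} and Proposition~\ref{prop:cyclic}, it suffices to realize
generators of $\tW$ as localizations of elements of $\Corr^0_0(\cB_I,\cB_I)$. If
$w$ has length zero, use $[w]$. If $w$ is a simple affine reflection, choose
$\xi\in X_{(p)}$ in the interior of the corresponding wall. This is possible because
the center is a torus, so that each root maps $X$ onto $\Z$. Then
$\loc(\sfb_\xi*\sa_\xi)=w-1$.
\end{proof}

\section{Deligne--Lusztig characters}

For $f\in\Q[X]$ put $\Alt(f)=\sum_{v\in W}\sgn(v)v(f)$. Put $\sR=\Q[X]^W$, and
\[
\Delta:=\Alt(t^\eta),\qquad
\chi_\nu:=\Alt(t^{\nu+\eta})/\Delta,\qquad
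\St:=\phi(\Delta)/\Delta .
\]
Let $\fa\subset\sR$ be the ideal generated by all $\phi(h)-h$.

The group $\operatorname{Res}_{k/\F_p}G_k$ has character lattice $X$ and Frobenius
$\phi$. Its derived group is simply connected, so centralizers of semisimple
elements are connected. For $y=t^\nu v\in\tW$, let $T_v$ be the maximal torus on
whose character lattice Frobenius acts by $\phi v^{-1}$. Let $\DL(y)$ be the
Deligne--Lusztig virtual character attached to $T_v$ and to the Teichm\"uller lift
of $\nu|_{T_v(\F_p)}$.

\begin{lem}\label{lem:DL}
\begin{enumerate}
\item Restriction to $G(k)$ identifies $\sR/\fa$ with $K_0(G(k))_\Q$. The element
$\St$ is a unit in this ring.
\item The reduction $\overline{\DL(t^\nu v)}$ is the trace of the $\sR/\fa$-linear
endomorphism $f\mapsto t^\nu\phi(v^{-1}f)$ of the free module $\Q[X]/\fa\Q[X]$.
\end{enumerate}
\end{lem}

Part (2) is a form of Jantzen's formula \cite{Jan81}.

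\begin{proof}
Extend scalars to $\bar\Q_p$. The scheme $\Spec\sR/\fa$ is the fixed locus of
$\phi$. Its points are represented by elements $s$ of the dual torus with
$\phi(s)\in Ws$. These have finite order prime to $p$. So the points are the
Teichm\"uller lifts of the semisimple classes of $G(k)$.

In exponential coordinates, the completed local ring of $\sR$ at $s$ is the ring of
$W_s$-invariant power series. On it $\phi$ acts through a linear map which is $p$
times a map of finite order. So $1$ is not an eigenvalue on the cotangent space,
and the fixed locus is reduced. Brauer characters now give the isomorphism in (1).
Up to a monomial, $\St$ is a product of factors
$1+t^{\alpha^\vee}+\dots+t^{(p-1)\alpha^\vee}$. None of them vanishes at a point of
order prime to $p$.

The fiber of $\Q[X]$ at $s$ is the product, over $s'\in Ws$, of the coinvariant
algebras of the groups $W_{s'}$. Our endomorphism preserves the factor at $s'$
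exactly when $s'$ comes from $T_v(\F_p)$. That factor contributes $\nu(s')$ times
the trace of $\phi v^{-1}$ on the coinvariant algebra. Let $C$ be the centralizer of
$s'$. By Molien's formula and the order formula for $C(\F_p)$, this trace is
\[
(-1)^{\operatorname{rk}C-\operatorname{rk}T_v}\,\#C(\F_p)_{p'}/\#T_v(\F_p),
\]
where $\operatorname{rk}$ is the $\F_p$-rank. The sum of the contributions is
$\DL(t^\nu v)(s)$, by \cite[Theorems~4.2 and~7.1]{DL76}.
\end{proof}

Let $\beta\in\sK$ be the product of the positive roots of $\GG$. Put
\[
\Xi:=\Delta/\beta,\qquad\Theta:=\Xi^{e-1}\beta^{-1}\mathbf s_0 .
\]
Both $\Xi$ and $\sR$ are central in $\sK\rtimes\tW$. For $v\in W$ we have
$v\Theta=\Theta$ and $\Theta v=\sgn(v)\Theta$. The hypothesis of the next
proposition is verified in Corollary~\ref{cor:members}.

\begin{prop}\label{prop:algebra}
Suppose that $\Xi^e$ and $\Theta$ lie in $\sM$. Then there is a linear map
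$\cZ:K_0(G(k))_\Q\to\Cyc(\bar\rho)_\Q$ such that, for all $h\in\sR$ and $y\in\tW$,
\[
\Tr(h\,\Xi^e\,y)=\sgn(y)\,\cZ\bigl(h\,\overline{\DL(y)}\bigr).
\]
\end{prop}

\begin{proof}
Since $\sR$ is central, \eqref{eq:cyclic} shows that $\Tr$ kills $\fa\sM$. It also
gives $\Tr(\Theta\,v(f))=\sgn(v)\Tr(\Theta f)$ for $f\in\Q[X]$ and $v\in W$. So
there is a linear map $\cZ_1$ on $\sR/\fa$ with
\[
\Tr(\Theta f)=\cZ_1(\Alt(f)/\Delta).
\]

The pairing $\langle f,f'\rangle=\Alt(ff')/\Delta$ on the free $\sR$-module $\Q[X]$
is perfect \cite[\S1.6]{KL87}. Let $(a_i)$ and $(b_i)$ be dual bases. Expand the
identity $f=\sum a_i\langle b_i,f\rangle$, and use the linear independence of field
automorphisms. We find that $\sum a_iv(b_i)$ is $\Delta$ for $v=1$ and is $0$
otherwise. In other words $\sum a_i\mathbf s_0b_i=\Delta$. Applying $\phi$ gives
\begin{equation}\label{eq:morita}
\sum_i\phi(a_i)\,\Theta\,\phi(b_i)=\St\cdot\Xi^e .
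\end{equation}

Let $y=t^\nu v$. Use \eqref{eq:cyclic} first to move $\phi(a_i)$ to the right, and
then to move $v$ to the left, where $\Theta$ absorbs it:
\[
\Tr(\St\,h\,\Xi^ey)=\sum_i\Tr\bigl(\Theta\,h\,\phi(b_i)\,t^\nu\,v(a_i)\,v\bigr)
=\cZ_1\Bigl(h\sum_i\langle t^\nu\phi(b_i),v(a_i)\rangle\Bigr).
\]
The bases $v(b_i)$ and $\sgn(v)v(a_i)$ are dual. So the last sum is
$\sgn(v)\overline{\DL(y)}$ modulo $\fa$, by Lemma~\ref{lem:DL}(2). Now put
$\cZ(h)=\cZ_1(\St^{-1}h)$.
\end{proof}

\section{Example: $\GL_2$}

Let $\bG=\GL_2$, $F=\Q_p$ and $\eta=(1,0)$, and let $s\in W$ be the reflection. Then
$\Theta=\beta^{-1}(1-s)$, and \eqref{eq:morita} reads
\[
t^{(p,0)}\Theta-\Theta t^{(0,p)}=\St\cdot\Xi .
\]
The computation above gives
\begin{align*}
\Tr(\Xi\,t^{(a,b)})&=\cZ(\chi_{(a,b)})+\cZ(\chi_{(b+p-1,a)}),\\
\Tr(\Xi\,t^{(a,b)}s)&=\cZ(\chi_{(a-1,b+1)})+\cZ(\chi_{(b+p-1,a)}).
\end{align*}
These are the familiar reductions of the principal series and of the cuspidal
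representations of $\GL_2(\F_p)$.

Taking $h=\chi_{(1,0)}$ in $\Tr(\Xi h)=\Tr(\phi(h)\Xi)$ gives
\[
\Tr(\chi_{(p,0)}\Xi)=\Tr(\chi_{(1,0)}\Xi)+\Tr(\chi_{(p-1,1)}\Xi),
\]
which reflects the decomposition of $\operatorname{Sym}^p$. The corresponding
identity fails in $\sM$. It holds only after taking the trace.

\bigskip
\phantomsection
\addcontentsline{toc}{part}{Part III: The $p$-adic families}
\noindent{\large Part III: The $p$-adic families}

\section{Hecke cycles over $\cO$}\label{sec:hecke}

Fix $\zeta\in pX_{(p)}$, and $m$ prime to $p$ with $m\zeta\in X$. In this section
we use the coordinates $u^{-\zeta}gu^\zeta$ on loops and $u^{-\zeta}\cdot\epsilon$ on
cocycles. Let $\boldsymbol\mu_m$ act by scaling $u^{1/m}$ and conjugating by the
cocharacter $m\zeta$. The loops and cocycles defined over $\fS$ are the invariant
ones.

Put $\fb=u^{1/m}E$. For an arbitrary $\cO$-algebra $A$, let $P^{[n]}(A)$ be the
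group of invariant elements of $\bG((\fS_m/\fb^n)\otimes_{\Z_p}A)$. Let
$Z'^{[n]}(A)$ be the set of invariant cocycles in
$\bG((\fD_m/\fb^n)\otimes_{\Z_p}A)$ that are $1$ modulo $\fb$. These tensor
products are not completed. If $p$ is nilpotent in $A$, the limits over $n$ are
$P_\zeta(A)$ and $Z'_\zeta(A)$. Modulo $\varpi$ we recover a cofinal system of the
earlier truncations.

\begin{lem}\label{lem:generic}
The functor $Z'^{[n]}$ is a smooth affine $\cO$-scheme, and the transition maps are
smooth and surjective. On the generic fiber, the group $\ker(P^{[n]}\to P^{[1]})$
acts simply transitively on $Z'^{[n]}$.
\end{lem}

\begin{proof}
For $i\ge1$, let $C^\bullet$ be the invariant part of
$\Lie\bG\otimes(\fb^i\fD_m^{(\bullet)}/\fb^{i+1})\otimes\cO$. Its terms are
$p$-complete and flat. Modulo $\varpi$ it is an iterated extension of
$\operatorname{rank}C^0$ copies of the complex in Lemma~\ref{lem:ring}(2). Hence
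$C^\bullet$ is exact in degrees $\ge2$, and its module $Z^1$ of $1$-cocycles is free
of the same rank as $C^0$. This persists under any base change, since all the
kernels are flat. Now argue as in Lemma~\ref{lem:smooth}.

For the last assertion it suffices to show that $C^0\to Z^1$ is injective. After
inverting $p$, the complex splits over the zeros of $\fb$. At $u=0$ the differential
is multiplication by $(1+E(0)x)^{i/m}-1$. At $E=0$ it is multiplication by
$(1+\pi E'(\pi)x)^i-1$. Both are nonzero.
\end{proof}

Let $\Gr_\zeta/\cO$ classify $\boldsymbol\mu_m$-equivariant modifications of the
trivial bundle along $E=0$ that have the same type $\zeta$ at $u=0$. It is open and
closed in the $\boldsymbol\mu_m$-fixed locus of a Beilinson--Drinfeld Grassmannian,
so it is ind-projective. Modulo any power of $\varpi$ it is $L\GG/P_\zeta$. Write
$E=\prod_{i=1}^e(u-\pi_i)$ with $\pi_i\in W(k)\otimes\cO$. The geometric generic
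fiber of $\Gr_\zeta$ is a product of $e$ affine Grassmannians of $\GG$, with loop
variables $u-\pi_i$.

Let $\mu\in X^e$, where each $\mu_i$ is either regular dominant or zero. Put
$g_\mu=\prod(u-\pi_i)^{\mu_i}$. For large $n$, consider the orbit of $(1,g_\mu)$
under the generic fiber of $P^{[n]}$. Let
\[
H^{[n]}\subset Z'^{[n]}\times\Gr_\zeta
\]
be its Zariski closure.

By Lemma~\ref{lem:generic}, the stabilizer of the cocycle $1$ consists of the
elements that are constant near each zero of $\fb$. So the orbit is isomorphic to
the product of $Z'^{[n]}[1/p]$ and
\[
\mathrm{Fl}_\mu:=\prod_i\GG\cdot(u-\pi_i)^{\mu_i}.
\]
In particular it is smooth, and closed in the generic fiber. The schemes $H^{[n]}$
are flat over $\cO$, and are compatible under pullback in $n$. Write $H$ for their
limit.

\begin{lem}\label{lem:hecke}
On $H$, the cocycle $g^{-1}\cdot\epsilon$ is integral, and it is $1$ modulo
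$u^{1/m}\prod_{\mu_i=0}(u-\pi_i)$. The special fiber of $H$ defines a
correspondence $\sh^\mu_\zeta$ of degree $0$ from $\cB'_\zeta$ to $\cB_\zeta$, of
relative dimension $\dim\mathrm{Fl}_\mu$. It satisfies
\[
\loc(\sh_\zeta^\mu)=\prod_{\mu_i\ne0}\frac{\Alt(t^{\mu_i})}\beta\cdot\mathbf 1_\zeta .
\]
\end{lem}

\begin{proof}
We have $(u_1-\pi_i)/(u-\pi_i)=1+x\,uE/(u-\pi_i)$. So the first assertion holds at
$(1,g_\mu)$, and hence on its orbit by \eqref{eq:u1}. It asserts the vanishing of
elements in a flat module, so it extends to the flat closure.

Specialization over $\cO$ commutes with Gysin maps and with proper pushforward
\cite[\S20.3]{Ful98}. So $\loc(\sh_\zeta^\mu)$ is the specialization of the class of
$\mathrm{Fl}_\mu$. The fixed points of $\mathrm{Fl}_\mu$ are the
$\prod(u-\pi_i)^{v_i\mu_i}$ with $v_i\in W$. The tangent weights at such a point have
product $\prod_{\mu_i\ne0}\sgn(v_i)\beta$. The point specializes to
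$u^{\sum v_i\mu_i}$.
\end{proof}

\begin{cor}\label{cor:members}
Both $\Xi^e$ and $\Theta$ lie in $\sM$.
\end{cor}

\begin{proof}
Choose $\xi$ in the base alcove, so close to $0$ that $\zeta=\phi\xi$ also lies in
it. For $\mu=(\eta,\dots,\eta)$ we get $\loc(\Phi_\xi*\sh^\mu_\zeta)=\Xi^e$.

Now take $\mu=(\eta,\dots,\eta,0)$. By Lemma~\ref{lem:hecke}, on the special fiber
$g^{-1}\cdot\epsilon$ lies in $Z(P_{\zeta,1+})\subset Z_0$. So the pushforward of
$\sh_\zeta^\mu$ along $L\GG/I\to L\GG/P_0$ is a correspondence $\sh'$ from
$\cB'_\zeta$ to $\cB_0$. Its localization is $\Xi^{e-1}\mathbf 1_0$. Then
$\Phi_\xi*\sh'*\sa_0$ has relative dimension $D$, and its localization is
$\pm\Theta$.
\end{proof}

\section{Potentially crystalline deformation rings}

\subsection{Tame types}
A tame inertial type $\tau$ is a conjugacy class of homomorphisms
$I_F\to\bG(\bar\Q_p)$, of finite order $m$ prime to $p$, that extend to the Weil
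group. Let $\omega_m(\gamma)=\gamma(\pi^{1/m})/\pi^{1/m}\in W(\bar k)^\times$. For each
$j:k\to\F$, embed these roots of unity in $\bar\Q_p$ through an extension of $j$.
Then $\tau$ is conjugate to $(m\xi_j)\circ\omega_m$ for some
$\xi_j\in\frac1mX_*(\bT)$.

The $\tW$-orbit of $\xi=(\xi_j)\in X_{(p)}$ is well defined, and it contains
$\zeta:=\phi\xi$. Choose $\xi$ in the closure of the base alcove. The elements of
$\tW$ sending $\xi$ to $\zeta$ form a coset $wW_\xi$. The roots integral on $\zeta$
are the images under $\varsigma$ of the roots integral on $\xi$. So we can choose
$w$ to carry the set of weights of $\Lie P_\xi/\Lie I$ to its image under
$\varsigma$. Then
\begin{equation}\label{eq:w}
w(\beta_\xi)=\varsigma(\beta_\xi),\qquad
\phi(\mathbf 1_\xi)=\mathbf 1_\zeta=w\mathbf 1_\xi w^{-1}.
\end{equation}

\begin{defn}\label{def:type}
Put $\displaystyle\sigma(\tau):=\frac{\sgn(w)}{\#W_\xi}\sum_{v\in W_\xi}\DL(wv)$.
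\end{defn}

This is the irreducible semisimple character of \cite[Theorem~10.7]{DL76}. It is
trivial when $\tau$ is trivial. For $\GL_n$ it is the usual type for potentially
crystalline representations.

\subsection{The generic fiber}
Fix $\lambda$, and take $\mu_i=\lambda_i+\eta$ in Section~\ref{sec:hecke}. Over
$\operatorname{Spf}\cO$, and in the original coordinates, put
\[
\cY:=\bigl[\{\text{pairs }(\epsilon,g):\epsilon\in Z_\xi,\
(\varphi(\epsilon),\,g\dot w^{-1}P_\zeta)\in H\}/P_\xi\bigr].
\]
The construction of Lemma~\ref{lem:YR} applies over all Artinian quotients of $R$.
It gives a projective $R$-scheme $\cY_R$. At closed points $\cY_R$ is formally
smooth over $\cY$, of relative dimension $\dim\bG$.

\begin{prop}\label{prop:genericfiber}
For every $\bar\rho$, the map $\cY_R[1/p]\to\Spec R[1/p]$ is an isomorphism onto
$\Spec R^{\lambda+\eta,\tau}[1/p]$.
\end{prop}

\begin{proof}
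Let $C$ be a finite flat local $\cO$-algebra. Let $(\epsilon,g)$ be a compatible
system of pairs over the rings $C/p^a$, with $y$ and $\rho$ as in \eqref{eq:rho}.
For $\xi'\in\frac1mX$ put
\[
\epsilon^\sharp=u^{-\xi'}\cdot\epsilon,\qquad
g^\sharp=u^{-\phi\xi'}gu^{\xi'},\qquad y^\sharp=u^{-\xi'}y .
\]
Call the pair \emph{$\xi'$-integral} if $\epsilon\in Z_{\xi'}$ and
$g^\sharp\in\bG((\fS_m\otimes C)[1/E])$. Points of $\cY(C)$ are $\xi$-integral.

For an integral pair, $y^\sharp$ is invertible over $A_{\inf}\otimes C$ once
$\varphi^{-1}([\varepsilon]-1)$ is inverted \cite[Lemma~4.26]{BMS18}. Here
$\varepsilon$ is a compatible system of primitive $p$-power roots of unity. So
$y^\sharp\in\bG(B_{\mathrm{dR}}^+\otimes C)$ and
$\varphi^2(y^\sharp)\in\bG(B_{\mathrm{cris}}\otimes C)$.

\emph{Step 1: a $\xi'$-integral pair is potentially crystalline, with the type given
by $\xi'$.} We use Dwork's trick, as in \cite[Lemma~1.2.6]{Kis06}. Let $b$ be the
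value of $g^\sharp$ at $u=0$. Starting from $1$, iterate
$s\mapsto(g^\sharp)^{-1}\varphi(s)b$. This converges on the disc $|u|<|\pi|$ to a
$\boldsymbol\mu_m$-invariant element $s$, with $s(0)=1$ and
$\varphi(s)b=g^\sharp s$. The element $\varphi^2(s)$ has coefficients in
$B_{\mathrm{cris}}^+$. The identities in this step are understood after applying
$\varphi^2$.

The element $d=(s^{-1}\cdot\epsilon^\sharp)(\gamma)$ is $1$ modulo $u^{1/m}$, and it
satisfies $d=b^{-1}\varphi(d)b$. In $A_{\mathrm{cris}}$, the elements
$\varphi^n(u^{1/m})$ tend to zero faster than any geometric progression. Iterating
gives $d=1$. So \eqref{eq:rho} becomes
\[
\gamma(y')=\omega_m(\gamma)^{-m\xi'}\,y'\rho(\gamma),\qquad y':=s^{-1}y^\sharp .
\]
Thus $\rho$ is crystalline over $F(\pi^{1/m})$, and inertia acts on its periods
through $\omega_m^{m\xi'}$.

\emph{Step 2: a $\xi$-integral pair lies in $\cY(C)$ if and only if its Hodge type
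is $\mu$.} By Lemma~\ref{lem:generic} we have $\varphi(\epsilon^\sharp)=h\cdot1$,
where $h$ is defined over the $\fb$-adic completion of $\fS_m\otimes C[1/p]$. Since
$C$ is flat, the pair lies in $\cY(C)$ exactly when $h^{-1}g^\sharp$ defines a point
of $\mathrm{Fl}_\mu$.

View $h$ in $\bG(B_{\mathrm{dR}}^+\otimes C)$. Then
$y''=h^{-1}\varphi(y^\sharp)=h^{-1}g^\sharp y^\sharp$ satisfies
$\gamma(y'')=y''\rho(\gamma)$ whenever $\gamma$ fixes $\pi^{1/m}$. So $y''$ is a de
Rham period matrix. As $y^\sharp$ is invertible over $B_{\mathrm{dR}}^+$, the point
$h^{-1}g^\sharp$ of the affine Grassmannian is the lattice
$\mathrm{Fil}^0(D_{\mathrm{dR}}\otimes B_{\mathrm{dR}})$. It lies in
$\mathrm{Fl}_\mu$ exactly when the Hodge filtration has type $\mu$.

\emph{Step 3: if $C$ is a discrete valuation ring, every $\rho$ of type
$(\mu,\tau)$ comes from $\cY(C)$.} The restriction of $\rho$ to $F(\pi^{1/m})$ is
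crystalline. So the \'etale $\varphi$-module over $\fS_m$ contains a unique lattice
of finite height \cite[Proposition~2.1.12]{Kis06}, which is a $\bG$-torsor
\cite[\S1.3]{Kis10}. By uniqueness it is $\boldsymbol\mu_m$-stable. An equivariant
torsor on the formal disc is determined by its fiber at the origin. So after a
change of basis the lattice is given by $u^{\xi'}$, for some $\xi'\in\frac1mX$.

By \cite[Theorem~1.2]{BS23}, the lattice underlies a prismatic $F$-crystal whose
\'etale realization is the restriction of $\rho$. Evaluate this crystal on the two
maps $\fS_m\to\fD_m$. We find that $\epsilon^\sharp$ is integral. It is $1$ modulo
$u^{1/m}$, because the two maps agree modulo $u^{1/m}$. So the pair is
$\xi'$-integral. Step 1 gives $\xi'\in\tW\xi$, and we may assume $\xi'=\xi$. Now
apply Step 2.

\emph{Step 4.} By properness, a point of $\cY_R$ in a finite local
$\cO[1/p]$-algebra comes from some $C$ as above. By the uniqueness of lattices of
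finite height, it is determined by $\rho$. So our projective morphism is a closed
immersion, as in \cite[Proposition~1.6.4]{Kis08}. By Steps 1 and 2 it factors
through $\Spec R^{\lambda+\eta,\tau}[1/p]$. By Step 3 it meets every closed point
of this scheme, which is reduced and Jacobson.
\end{proof}

\subsection{The special fiber}
The stack $\cY$ need not be flat, and its special fiber may have dimension larger
than $D$. The Gysin pullback corrects for this.

\begin{prop}\label{prop:special}
We have
$[R^{\lambda+\eta,\tau}/\varpi]=\Tr(\Phi_\xi*\sh_\zeta^{\lambda+\eta}*[w])$.
\end{prop}

\begin{proof}
Put $\cB'^{[n]}=[Z'^{[n]}/P^{[n]}]$ and $\cH^{[n]}=[H^{[n]}/P^{[n]}]$. Modulo
$\varpi^a$, the ideal $\varphi(\fb^n)$ lies in $(\fb^{pn-n_a})$ for a constant $n_a$.
So for $n$ large in terms of $a$, the formula
\[
(\epsilon',g)\mapsto\varphi\bigl((g\dot w)^{-1}\cdot\epsilon'\bigr)
\]
defines a second map $\cH^{[n]}\to\cB'^{[n+1]}$ modulo $\varpi^a$. Let $\cY_a^\der$
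be the derived pullback of $\cH^{[n]}$ along the diagonal of $\cB'^{[n]}$, over
$\cO/\varpi^a$. As in Section~\ref{sec:corr}, it is independent of $n$. Its
classical truncation is $\cY\otimes\cO/\varpi^a$. Since $H^{[n]}$ is flat over
$\cO$, the $\cY_a^\der$ are compatible under derived reduction.

Fix one level $n_0$. Each $\cY_a^\der$ is quasi-smooth over
$\cH^{[n_0]}\otimes\cO/\varpi^a$, of virtual dimension $D$ over $\cO/\varpi^a$. So a
small smooth affine chart $\Spec B_1$ of $\cY_1^\der$ is a Koszul algebra over a
smooth $H^{[n_0]}_\F$-algebra. Lift it to compatible charts $\Spec B_a$, and put
$B=\varprojlim B_a$. Lift the smooth algebra and the equations. By derived
Nakayama,
\[
B\simeq\operatorname{Kos}(S;f_1,\dots,f_r),
\]
where $S$ is the $\varpi$-adic completion of a smooth $H^{[n_0]}$-algebra. In
particular the modules $\pi_iB$ are finite over $\pi_0B$. They glue to coherent
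sheaves $\mathcal T_i$ on $\cY$, with $\mathcal T_0=\cO_\cY$.

The ring $S[1/p]$ is regular, because $H^{[n_0]}$ has smooth generic fiber. Apply
Proposition~\ref{prop:genericfiber} to the representations at the closed points of
the chart, enlarging $\F$ if necessary. It shows that $\pi_0B[1/p]$ is zero or has
the expected dimension $\dim S[1/p]-r$. Hence the Koszul complex has no higher
homology after inverting $p$. So $\mathcal T_i$ is killed by a power of $\varpi$ for
$i>0$.

A coherent sheaf $\mathcal T$ killed by a power of $\varpi$ satisfies
$[\mathcal T/\varpi]=[\mathcal T[\varpi]]$ in the Grothendieck group of coherent
sheaves on $\cY_\F$. Let $\cY^\fl\subset\cY$ be the flat closure. In that group we
therefore have
\[
[\cO_{\cY_1^\der}]
=\sum_i(-1)^i\bigl([\mathcal T_i/\varpi]-[\mathcal T_i[\varpi]]\bigr)
=[\cO_{\cY^\fl_\F}].
\]
The left side is the $K$-theoretic Gysin pullback of the structure sheaf of
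$\cH^{[n]}_\F$. The right side is supported in dimension $D$. Apply the
Riemann--Roch transformation, which commutes with Gysin pullback up to a Todd class
(\cite[Chapter~18]{Ful98}, \cite{EdG00}). The terms of dimension $D$ give
\[
\diag^![\cH^{[n]}_\F]=[\cY^\fl_\F]\quad\text{in }A_D(\cY_\F).
\]

Now apply \eqref{eq:push}. The left side becomes
$\Tr(\sh_\zeta^{\lambda+\eta}*[w]*\Phi_\xi)$, which is the stated trace by
Proposition~\ref{prop:cyclic}. The right side becomes the pushforward of the divisor
of $\varpi$ on $\cY_R^\fl$. The map $\cY_R^\fl\to\Spec R^{\lambda+\eta,\tau}$ is
proper, and is an isomorphism after inverting $p$. So this pushforward is
$[R^{\lambda+\eta,\tau}/\varpi]$.
\end{proof}

\section{The Breuil--M\'ezard conjecture}

\begin{thm}\label{thm:BM}
There is a unique homomorphism $\cZ:K_0(G(k))\to\Cyc(\bar\rho)$ such that
$[R^{\lambda+\eta,\tau}/\varpi]=\cZ(\overline{V(\lambda)\otimes\sigma(\tau)})$ for
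all dominant $\lambda$ and all tame $\tau$.
\end{thm}

\begin{proof}
Let $\cZ$ be given by Proposition~\ref{prop:algebra} and
Corollary~\ref{cor:members}. It does not depend on $\lambda$ or $\tau$. The class of
$\overline{V(\lambda)}$ is $\chi:=\prod_i\chi_{\lambda_i}$. Put
$c=\Phi_\xi*\sh_\zeta^{\lambda+\eta}*[w]$. By Lemmas~\ref{lem:mult}
and~\ref{lem:hecke} we have $\loc(c)=\chi\,\Xi^e\,w\mathbf 1_\xi$. By
Lemma~\ref{lem:ab} and \eqref{eq:w},
\[
\loc(\sfb_\xi*c*\sa_\xi)
=(-1)^{N_\xi}\varsigma(\beta_\xi)\,\chi\,\Xi^e\,w\,\beta_\xi^{-1}\mathbf s_\xi
=(-1)^{N_\xi}\chi\,\Xi^e\,w\,\mathbf s_\xi .
\]
By Proposition~\ref{prop:cyclic} and Lemma~\ref{lem:ab},
\[
\Tr(\sfb_\xi*c*\sa_\xi)=\Tr(c*\sa_\xi*\sfb_\xi)=(-1)^{N_\xi}\,\#W_\xi\,\Tr(c).
\]
Propositions~\ref{prop:special} and~\ref{prop:algebra} now give
\[
[R^{\lambda+\eta,\tau}/\varpi]=\Tr(c)
=\frac1{\#W_\xi}\sum_{v\in W_\xi}\sgn(v)\Tr(\chi\,\Xi^e\,wv)
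=\cZ\bigl(\chi\,\overline{\sigma(\tau)}\bigr).
\]
The classes $\overline{V(\lambda)}$ span $K_0(G(k))$ over $\Z$. So the case of trivial
$\tau$ shows that $\cZ$ is unique and takes integral values.
\end{proof}

\section{The existence of crystalline lifts of prescribed weight}

\begin{thm}\label{thm:lifts}
Suppose that $\bar\rho$ has a potentially crystalline lift of regular Hodge type and
tame inertial type.
\begin{enumerate}
\item It has a crystalline lift of Hodge type $\lambda+\eta$ for some $\lambda$ with
$\lambda_2=\dots=\lambda_e=0$ and $0\le\langle\alpha,\lambda_1\rangle\le p-1$ for all
simple roots $\alpha$ of $\GG$.
\item There are a character $\psi$ of $Z_G(k)$ and an integer $N$ as in
Theorem~\ref{thm:intro-lifts}.
\end{enumerate}
\end{thm}

\begin{proof}
By hypothesis $\cZ\ne0$. The classes $\overline{V(\lambda)}$ with $\lambda$ as in (1)
span $K_0(G(k))$, by Steinberg's restriction theorem and induction on the height of
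$\lambda_1$. So $\cZ$ is nonzero on one of them. This proves (1).

The torus $Z_G$ is dual to the abelianization of $\bG$. The reduction of a
crystalline character, restricted to inertia, is the product of fundamental
characters given by its weights. So all $\lambda$ for which $\bar\rho$ has a
crystalline lift of type $\lambda+\eta$ give the same central character $\psi$. Let
$\Lambda\subset X^e$ be the lattice coset of weights with this central character.

Let $m(\lambda)\ge0$ be the Hilbert--Samuel multiplicity of
$R^{\lambda+\eta,1}/\varpi$. It is positive exactly when a lift exists. By
Theorem~\ref{thm:BM} there are constants $c_s\in\mathbb C$, indexed by the semisimple
classes of $G(k)$, such that
\[
m(\lambda)=\sum_sc_s\prod_i\chi_{\lambda_i}(s).
\]
By the Weyl character formula, the term of $s$ is a sum $\sum\lambda(s')p_{s'}(\lambda)$
over the $W^e$-conjugates $s'$ of $(s,\dots,s)$. Here $p_{s'}$ is a constant times the
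product of the $\langle\alpha,\lambda+\eta\rangle$ over those positive roots $\alpha$
of $\GG^e$ with $\alpha^\vee(s')=1$. If $s$ is not central, at least one factor of the
Weyl dimension formula is missing. Hence, for $\lambda\in\Lambda$ at distance at least
$N$ from the walls,
\[
m(\lambda)=\bigl(c+O(1/N)\bigr)\dim V(\lambda),\qquad
c:=\sum_{s\in Z_G(k)}c_s\psi(s).
\]

It remains to show that $c>0$. Divide $\Lambda$ into cosets of a sublattice of finite
index on which all the $s'$ are trivial. On the dominant part of each coset, $m$ is a
polynomial with nonnegative values. The function $\lambda\mapsto\lambda(s')$ is
constant on $\Lambda$ only if $s$ is central. So the average of these polynomials is
$c\dim V(\lambda)$. By (1) they are not all zero. Their homogeneous parts of the
largest occurring degree are nonnegative on the dominant cone, and so cannot cancel.
Thus $c>0$.
\end{proof}

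\end{document}
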